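\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Surface Subgroups from Randomly Bent Hexagons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof that every cocompact lattice in $\SO^+(n,1)$, $n\ge3$, has a surface subgroup. For even $n$ this is a theorem of Kahn and Rao. The proof is the same in all dimensions, and it uses neither good pants nor mixing of the frame flow.
\end{abstract}

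\tableofcontents

\section{Introduction}

By a \emph{surface subgroup} we mean a subgroup isomorphic to the fundamental group of a closed orientable surface of genus at least two.

Lackenby \cite{Lac10} found such subgroups in arithmetic lattices of $\SO^+(3,1)$, and Kahn and Markovi\'c \cite{KM12} found them in all its cocompact lattices. Hamenst\"adt \cite{Ham15} carried the method of \cite{KM12} to the rank-one groups other than $\SO^+(n,1)$ with $n$ even, and Kahn, Labourie and Mozes \cite{KLM24} carried it to many groups of higher rank. The even dimensions were settled by Kahn and Rao \cite{KR26}. We give a new proof of their theorem, which covers the odd dimensions as well.

\begin{thm}\label{main}
Let $n\ge3$, and let $\Gamma<\SO^+(n,1)$ be a cocompact lattice. Then $\Gamma$ has a surface subgroup.
\end{thm}

The lattice may have torsion. The subgroups we obtain can be taken nearly Fuchsian, in the sense of the estimate \eqref{qi} below.

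The proofs in \cite{KM12,Ham15,KR26} assemble a surface from pairs of pants with very long cuffs. Exponential mixing controls how these pants are distributed around each closed geodesic, Hall's Marriage Theorem pairs them off, and a delicate theorem shows that the result is incompressible. In even dimensions one must also exclude gaps in the distribution that would separate a normal direction from its opposite. This is the purpose of the monodromy and volume estimates of \cite{KR26}.

We use none of these ingredients. Our building block is one right-angled hexagon of fixed size, whose sides we call \emph{seams} and \emph{cuffs} alternately. We regard a point of $X=\Gamma\backslash\SO^+(n,1)$ as a framed copy of this hexagon in $\Gamma\backslash\HH^n$. We look for finitely many copies that fit together, four at each vertex, with a small error across each side. The steps are these.
\begin{enumerate}
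\item Cross each seam with a small random error, consisting of a shear along the seam and a rotation around it. The law of the error is exactly invariant under the half-turns about the two adjacent cuffs.
\item Crossing two seams alternately gives a random walk in $X$ that follows a cuff. Close it up to a random loop of fixed length, without changing the law of any three consecutive hexagons.
\item Given a hexagon and its neighbors across the three seams, choose a loop along each of the three cuffs, independently. The two loops that cross a given seam then have a joint law which looks the same from both sides of that seam.
\item Round everything to a finite subset of $X$. The symmetries in Steps 1 and 3 become finitely many linear equations, and an integer solution gives a closed surface.
\item Since the hexagon was fixed before the size of the error, deduce incompressibility from the usual local-to-global argument.
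\end{enumerate}
The half-turn in Step 1 is applied to each frame of a loop separately. It need not commute with the monodromy of any closed geodesic, and so the parity of $n$ never enters.

The closest earlier work is Bowen's \cite{Bow09}. He showed that a free group of isometries can be perturbed, after passing to finite index, into any cocompact lattice, and he asked whether the same holds for surface groups. The rounding, the passage from measures to integer weights, and the deduction of injectivity all follow his paper. Describing a surface with prescribed boundary by linear equations, on pieces that remember their positions along that boundary, is an idea from Calegari \cite{Cal09} and Calegari--Walker \cite{CW15}. What we add is an exact solution of such equations, in Steps 1--3. It is built from classical tools: bending (see \cite{JM87}), Doeblin's minorization argument, and the relatively independent product of measures \cite{Fur77}.

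Section \ref{sec:geometry} describes the hexagon and the random errors. Section \ref{sec:loops}, the core of the paper, carries out Steps 2 and 3. Section \ref{sec:gluing} proves the incompressibility criterion, glues the hexagons, and deduces Theorem \ref{main}.

\section{Some geometry of a right-angled hexagon}\label{sec:geometry}

Fix $n\ge3$ and a cocompact lattice $\Gamma$ in $G=\SO^+(n,1)$. Then $X=\Gamma\backslash G$ is a compact connected manifold. The group $G$ acts on it from the right, preserving a smooth probability measure $\mu$.

\subsection{The reflection group}

Fix a compact right-angled hexagon in $\HH^2$. Call the lines containing its sides, in cyclic order,
\[
\alpha_1,\ \beta_3,\ \alpha_2,\ \beta_1,\ \alpha_3,\ \beta_2 .
\]
The $\alpha_i$ are the \emph{seams} and the $\beta_k$ are the \emph{cuffs}, and $\alpha_i$ meets $\beta_k$ orthogonally when $i\ne k$. Let $s_i$ and $r_k$ be the reflections in $\alpha_i$ and $\beta_k$, and let $S$ be the set of these six reflections. By Poincar\'e's polygon theorem, they generate a discrete group $\Lambda$ with the hexagon as a fundamental domain, and
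\begin{equation}\label{presentation}
\Lambda=\langle\, S \mid s_i^2=r_k^2=1,\ \ (s_ir_k)^2=1 \text{ for } i\ne k\,\rangle .
\end{equation}
Four copies of the hexagon form a closed surface of genus two, so $\Lambda$ has a surface subgroup $\Lambda_0$ of index four.

We regard $\Lambda<\mathrm O^+(2,1)$ as a subgroup of $G$ through the embedding
\[
g\mapsto\diag(g,\det g,1,\dots,1).
\]
It acts as before on $\HH^2\subset\HH^n$, and each reflection becomes a half-turn that fixes its line pointwise.

\subsection{Random bending along a seam}

Let $Z_i<G$ be the subgroup fixing both endpoints of $\alpha_i$. It is isomorphic to $\R\times\SO(n-1)$, so it is connected, and it contains $s_i$. Give it the product of the standard bi-invariant metrics. For $\epsilon>0$, let $B_i\subset Z_i$ be the open $\epsilon$-ball about $s_i$, and let $\lambda_i$ be the normalized volume on $B_i$. The number $\epsilon$ is arbitrary until Section \ref{sub:gluing}.

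\begin{lem}\label{symmetry}
The measure $\lambda_i$ is invariant under inversion, and under conjugation by $r_k$ for $k\ne i$.
\end{lem}

\begin{proof}
The element $r_k$ maps $\alpha_i$ to itself and reverses its direction. So conjugation by $r_k$ acts on $Z_i$ by $(t,A)\mapsto(-t,uAu^{-1})$ for some $u\in\mathrm O(n-1)$. This map and inversion are both isometries of $Z_i$, and by \eqref{presentation} both fix $s_i$.
\end{proof}

\subsection{Bending along two seams}

A bend along one seam moves a frame in only some directions. Repeated bends along two seams move it in all directions.

\begin{lem}\label{submersion}
For $a\ne b$ there is an $m$ such that the product map
\[
\Phi\colon (Z_a\times Z_b)^m\to G,\qquad (\sigma_1,\dots,\sigma_{2m})\mapsto\sigma_1\cdots\sigma_{2m},
\]
is a submersion at some point of $(B_a\times B_b)^m$.
\end{lem}

\begin{proof}
We first check that the Lie algebras $\mathfrak z_a$ and $\mathfrak z_b$ generate $\mathfrak g=\bigwedge^2\R^{n,1}$. Let $\beta_k$ be the cuff meeting both seams. Take an orthonormal basis $e_0,\dots,e_n$ of $\R^{n,1}$ such that, in the hyperboloid model, $\beta_k$ spans $\langle e_0,e_1\rangle$ and $\HH^2$ spans $\langle e_0,e_1,e_2\rangle$. For $i=a,b$, let $p_i=\alpha_i\cap\beta_k$, and let $q_i\in\langle e_0,e_1\rangle$ be a unit vector orthogonal to $p_i$. Since $\alpha_i$ spans $\langle p_i,e_2\rangle$, the algebra $\mathfrak z_i$ contains $p_i\wedge e_2$, and it contains $q_i\wedge e_j$ for $j\ge3$. Both $\{p_a,p_b\}$ and $\{q_a,q_b\}$ are bases of $\langle e_0,e_1\rangle$. Hence $\mathfrak z_a+\mathfrak z_b$ contains $e_0\wedge e_j$ and $e_1\wedge e_j$ for all $j\ge2$. The remaining basis vectors of $\mathfrak g$ are the brackets
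\[
[e_0\wedge e_2,\,e_1\wedge e_2]=\pm e_0\wedge e_1,\qquad [e_0\wedge e_j,\,e_0\wedge e_l]=\pm e_j\wedge e_l .
\]

Let $H$ be the group generated by $Z_a$ and $Z_b$. The span of $\Ad(H)(\mathfrak z_a\cup\mathfrak z_b)$ is $\Ad(H)$-invariant. It is therefore closed under brackets with $\mathfrak z_a$ and $\mathfrak z_b$, and so it equals $\mathfrak g$. Choose a basis of $\mathfrak g$ of the form $\Ad(h_j)\xi_j$, with $h_j\in H$ and $\xi_j\in\mathfrak z_a\cup\mathfrak z_b$. The map
\[
(t_j)\mapsto\prod_j h_j\exp(t_j\xi_j)h_j^{-1}
\]
is a local diffeomorphism at $0$, and it factors smoothly through $\Phi$ when $m$ is large. Thus $\Phi$ is a submersion at some point. Since $\Phi$ is real analytic and its domain is connected, such points are dense.
\end{proof}

\section{Invariance for the measure on loops of hexagons}\label{sec:loops}

For $\{a,b,k\}=\{1,2,3\}$ with $a<b$, let $\chi_k$ be the law on $X^3$ of
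\[
(x,\ xz_a,\ xz_b),
\]
where $x,z_a,z_b$ are independent with laws $\mu,\lambda_a,\lambda_b$. It describes a random hexagon and its two neighbors along the cuff $\beta_k$. By Lemma \ref{symmetry} and the invariance of $\mu$,
\begin{equation}\label{flip}
\chi_k \text{ is invariant under } (x,x',x'')\mapsto(xr_k,\,x'r_k,\,x''r_k).
\end{equation}
In Sections \ref{sub:walk} and \ref{sub:closing} we fix $a,b,k$ and extend these three hexagons to a closed loop. In Section \ref{sub:three} we treat the three cuffs together. We only condition random variables with values in compact metric spaces, so regular conditional laws exist.

\subsection{The walk along a cuff}\label{sub:walk}

Let $\sigma_1,\sigma_2,\dots$ be independent, with $\sigma_t$ of law $\lambda_a$ for odd $t$ and of law $\lambda_b$ for even $t$.

\begin{lem}\label{doeblin}
There is an even $L>0$ such that, for every $x\in X$, the law of $x\sigma_1\cdots\sigma_L$ is at least $\frac23\mu$.
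\end{lem}

\begin{proof}
Give $G$ a left-invariant Riemannian metric and $X$ the quotient metric. By Lemma \ref{submersion}, the law of $\sigma_1\cdots\sigma_{2m}$ dominates a multiple of Haar measure on some open set. So it dominates a measure with a continuous, compactly supported density $\varphi\ge0$ that is positive on $gV$. Here $g\in G$, and $V$ is the open ball about $1$ of some radius $2\ell$.

For nonempty $A\subset X$, the set $AV$ is the open $2\ell$-neighborhood of $A$. If $AV\ne X$, connectedness gives a point at distance exactly $\ell$ from $A$, and the open $\ell$-ball about this point lies in $AV\setminus A$. All $\ell$-balls in $X$ have measure at least some $v>0$. Applying this to $Ag$, for a nonempty Borel set $A$, we get
\[
AgV=X\qquad\text{or}\qquad \mu(AgV)\ge\mu(A)+v .
\]
Fix an integer $h>1/v$. Then $x(gV)^h=X$ for every $x$. The continuous function
\[
(\Gamma g_1,\Gamma g_2)\mapsto\sum_{\gamma\in\Gamma}\varphi^{*h}(g_1^{-1}\gamma g_2)
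\]
is therefore positive on the compact space $X\times X$. It follows that the law $P(x,\cdot)$ of $x\sigma_1\cdots\sigma_{2mh}$ is at least $\delta\mu$, for some $\delta\in(0,1)$ independent of $x$.

Write $P=\delta\Pi+(1-\delta)P'$, where $\Pi(x,\cdot)=\mu$. Then $P'$ is a Markov kernel preserving $\mu$, so $\Pi P'=P'\Pi=\Pi$. Hence $P^q\ge(1-(1-\delta)^q)\Pi$. Take $L=2mhq$ with $q$ large.
\end{proof}

\subsection{Closing up the walk}\label{sub:closing}

We index the hexagons on the two sides of a closed cuff by a finite group. For $N\ge2$, let
\[
D_k=\langle s_a,s_b\mid s_a^2=s_b^2=(s_as_b)^N=1\rangle,\qquad E_k=D_k\times\langle r_k\mid r_k^2=1\rangle .
\]

\begin{defn}
A \emph{$k$-loop} is a map $c\colon E_k\to X$ with $c(gr_k)=c(g)r_k$ for all $g\in E_k$. The group $E_k$ acts on $k$-loops from the right by moving the base point: $(c\cdot h)(g)=c(hg)$.
\end{defn}

\begin{prop}\label{loops}
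For some $N$ there is an $E_k$-invariant probability measure $\nu_k$ on $k$-loops under which $(c(1),c(s_a),c(s_b))$ has law $\chi_k$.
\end{prop}

\begin{proof}
Let $x_0$ have law $\mu$ and be independent of the $\sigma_t$, and put $x_t=x_0\sigma_1\cdots\sigma_t$. Since $\mu$ is invariant, each $x_t$ has law $\mu$ and is independent of the sequence $(\sigma_1,\sigma_2,\dots)$. Since $\lambda_a$ and $\lambda_b$ are invariant under inversion, for $t\ge1$ we have
\begin{equation}\label{corner}
\begin{aligned}
(x_t,x_{t+1},x_{t-1})&\text{ has law }\chi_k\text{ if $t$ is even},\\
(x_t,x_{t-1},x_{t+1})&\text{ has law }\chi_k\text{ if $t$ is odd}.
\end{aligned}
\end{equation}

Let $K=L+2$, and consider the random path $(x_0,\dots,x_{K+1})$. Its first edge $(x_0,x_1)$ and its last edge $(x_K,x_{K+1})$ have the same law $\eta$. Apply Lemma \ref{doeblin} to the steps from $x_2$ to $x_K$. It shows that, given the first edge, the conditional law of the last edge is at least $\frac23\eta$. So the joint law of the two edges is
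\begin{equation}\label{split}
\tfrac23\,\eta\times\eta+\tfrac13\,\kappa ,
\end{equation}
where $\kappa$ is a probability measure with both marginals equal to $\eta$.

Choose a pair of edges $(u_0,u_1)$ with law $\kappa$, and an independent edge $u_2$ with law $\eta$. The three pairs $(u_j,u_{j+1})$, $j\in\Z/3\Z$, have laws $\kappa$, $\eta\times\eta$ and $\eta\times\eta$. Now shift the indices by an independent uniform element of $\Z/3\Z$. After this, each pair $(u_j,u_{j+1})$ has exactly the law \eqref{split}.

For each $j$, choose a path from the law of $(x_0,\dots,x_{K+1})$ conditioned to have first edge $u_j$ and last edge $u_{j+1}$. Each of these three paths, taken alone, has the unconditioned law. The last edge of each is the first edge of the next. Overlapping them along these edges gives a cyclic sequence $(y_t)_{t\in\Z/3K\Z}$, in which the $j$-th path is $(y_{jK},\dots,y_{jK+K+1})$. Any three consecutive terms lie in one of the paths, and $K$ is even. Hence \eqref{corner} holds for $(y_t)$ at every $t$.

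Put $N=3K/2$, and list the elements of $D_k$ as $w_0=1$, $w_1=s_a$, $w_2=s_as_b$, and so on. Define a $k$-loop by $c(w_t)=y_t$ and $c(w_tr_k)=y_tr_k$. By \eqref{corner} and \eqref{flip}, the triple $(c(g),c(gs_a),c(gs_b))$ has law $\chi_k$ for every $g\in E_k$. We take $\nu_k$ to be the law of $c\cdot h$, where $h$ is an independent uniform element of $E_k$.
\end{proof}

\subsection{Three loops through one hexagon}\label{sub:three}

Fix $E_k$ and $\nu_k$ as in Proposition \ref{loops}, for $k=1,2,3$. The next proposition will supply all of the gluing equations.

\begin{prop}\label{triple}
There is a random triple $(c_1,c_2,c_3)$ such that:
\begin{enumerate}
\item $c_k$ is a $k$-loop of law $\nu_k$, and $c_1(1)=c_2(1)=c_3(1)$ almost surely;
\item whenever $\{i,k,l\}=\{1,2,3\}$, the pair $(c_k\cdot s_i,\,c_l\cdot s_i)$ has the same law as $(c_k,c_l)$.
\end{enumerate}
\end{prop}

\begin{proof}
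Let $x,z_1,z_2,z_3$ be independent with laws $\mu,\lambda_1,\lambda_2,\lambda_3$. Given these, choose the three loops independently, drawing $c_k$ from $\nu_k$ conditioned on
\[
(c_k(1),\,c_k(s_a),\,c_k(s_b))=(x,\,xz_a,\,xz_b).
\]
The right side has law $\chi_k$, which by Proposition \ref{loops} is the law of the left side under $\nu_k$. This gives (1).

For (2), consider the edge $u=(x,xz_i)$, and call its law $\eta_i$. It can be read from either of the two loops:
\[
u=(c_k(1),c_k(s_i))=(c_l(1),c_l(s_i)).
\]
Let $\nu_k^u$ and $\nu_l^u$ be the conditional laws of $\nu_k$ and $\nu_l$ given this edge. The loop $c_k$ was drawn using only $u$ and $z_l$, and the loop $c_l$ using only $u$ and $z_k$. As $u,z_k,z_l$ are independent, $c_k$ and $c_l$ are conditionally independent given $u$. Their joint law is therefore
\begin{equation}\label{joining}
\int \nu_k^u\times\nu_l^u\,d\eta_i(u).
\end{equation}
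The action of $s_i$ preserves $\nu_k$ and $\nu_l$, and it replaces the edge $u$ of a loop by the reversed edge $\bar u$. Hence $\eta_i$ is invariant under reversal, and for almost every $u$ the action of $s_i$ carries $\nu_k^u$ to $\nu_k^{\bar u}$ and $\nu_l^u$ to $\nu_l^{\bar u}$. So it preserves \eqref{joining}.
\end{proof}

\section{Gluing and the main theorem}\label{sec:gluing}

We first say what it means for finitely many hexagons to fit together, and show that a close enough fit is incompressible. We then obtain such a fit from Proposition \ref{triple}.

\subsection{Gluing patterns and incompressibility}

\begin{defn}
Let $U$ be a neighborhood of $1$ in $G$. A \emph{$U$-pattern} is a nonempty finite set $\Omega$ with a right action of $\Lambda$, together with a map $f\colon\Omega\to X$ such that
\[
f(\omega t)\in f(\omega)\,tU\qquad\text{for all }\omega\in\Omega,\ t\in S.
\]
\end{defn}

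The following proposition is a version of the injectivity statement in \cite{Bow09}. We include the proof, which is the standard local-to-global argument. Let $o\in\HH^2$ be a point of the hexagon.

\begin{prop}\label{injective}
For each $\zeta\in(0,1)$ there is a neighborhood $U$ of $1$ with the following property. Let $(\Omega,f)$ be a $U$-pattern, and let $\Lambda_\omega$ be the stabilizer of a point $\omega\in\Omega$. Then there is a homomorphism $\rho$ from $\Lambda_\omega$ to a conjugate of $\Gamma$ such that
\begin{equation}\label{qi}
(1-\zeta)\,d(o,go)\le d(o,\rho(g)o)\le(1+\zeta)\,d(o,go)
\end{equation}
for all but finitely many $g\in\Lambda_\omega$. In particular, $\rho$ has finite kernel.
\end{prop}

\begin{proof}
For every $\omega\in\Omega$ and $t\in S$, choose $\rho(\omega,t)\in tU$ with $f(\omega t)=f(\omega)\rho(\omega,t)$. Extend this to words in $S$ by the rule
\begin{equation}\label{cocycle}
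\rho(\omega,gh)=\rho(\omega,g)\,\rho(\omega g,h).
\end{equation}
Then $f(\omega g)=f(\omega)\rho(\omega,g)$. For each fixed word $g$, the element $\rho(\omega,g)$ tends to the value of $g$ in $G$ as $U$ shrinks, uniformly over all patterns and all $\omega$.

Since $\Gamma$ is discrete and $X$ is compact, some neighborhood of $1$ contains no nontrivial element with a fixed point in $X$. If $g$ is one of the relators in \eqref{presentation}, then $\rho(\omega,g)$ fixes $f(\omega)$, and so it equals $1$ when $U$ is small. Thus $\rho$ is well defined on $\Omega\times\Lambda$. By \eqref{cocycle}, the map $g\mapsto\rho(\omega,g)$ is a homomorphism from $\Lambda_\omega$ to the stabilizer of $f(\omega)$ in $G$, which is a conjugate of $\Gamma$.

It remains to prove \eqref{qi}. As $\HH^n$ is Gromov hyperbolic \cite{Gro87}, there is a $\delta$ such that any four points satisfy
\[
d(w,y)+d(x,z)\le\max\{d(w,x)+d(y,z),\ d(w,z)+d(x,y)\}+\delta .
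\]
Let $\Delta$ be the diameter of the hexagon, and put $C=2\Delta+1$ and $R=(2C+\delta)/\zeta$. Only finitely many $h\in\Lambda$ have $d(o,ho)\le4R+2\Delta$. Take $U$ so small that $d(\rho(\omega',h)o,\,ho)\le1$ for all these $h$ and all $\omega'\in\Omega$.

Suppose $d(o,go)\ge R$. Divide the segment $[o,go]$ into $m$ pieces of equal length $\ell\in[R,2R]$. Choose $g_0=1,g_1,\dots,g_m=g$ in $\Lambda$ with $g_jo$ within $\Delta$ of the $j$-th division point, and put $y_j=\rho(\omega,g_j)o$. By \eqref{cocycle} we have $d(y_j,y_{j'})=d(o,\rho(\omega g_j,g_j^{-1}g_{j'})o)$, so
\[
\bigl|\,d(y_j,y_{j'})-|j-j'|\,\ell\,\bigr|\le C\qquad\text{when }|j-j'|\le2 .
\]
The triangle inequality now gives the upper bound in \eqref{qi}. For the lower bound, put $d_j=d(y_0,y_j)$. For $0<j<m$, the four-point inequality for $y_0,y_{j-1},y_j,y_{j+1}$ gives
\[
\max\{d_{j-1},d_{j+1}\}\ge d_j+\ell-2C-\delta\ge d_j+(1-\zeta)\ell .
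\]
Since $d_1\ge d_0+(1-\zeta)\ell$, induction shows that the maximum is always $d_{j+1}$. Hence $d_m\ge(1-\zeta)m\ell$, as required.
\end{proof}

\subsection{Gluing hexagons}\label{sub:gluing}

\begin{thm}\label{pattern}
A $U$-pattern exists for every neighborhood $U$ of $1$ in $G$.
\end{thm}

\begin{proof}
Choose $\epsilon$, and a symmetric neighborhood $V$ of $1$, so small that $VB_iV\subset s_iU$ and $Vr_kV\subset r_kU$ for all $i$ and $k$. Let $(c_1,c_2,c_3)$ be the random triple of Proposition \ref{triple} for this $\epsilon$. Write $S_k=\{s_a,s_b,r_k\}$, where $\{a,b,k\}=\{1,2,3\}$.

\medskip\noindent\textbf{1. Round the loops to finitely many types.}
Since $X$ is compact, there is a Borel map $p\colon X\to X$ with finite image and with $p(x)\in xV$ for all $x$. The \emph{type} of a $k$-loop $c$ is the map $p\circ c\colon E_k\to X$. Let $T_k$ be the finite set of types that have positive $\nu_k$-measure. Since $\nu_k$ is invariant, $E_k$ acts on $T_k$ by $(\tau\cdot h)(g)=\tau(hg)$.

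Almost every $k$-loop satisfies $c(s_i)\in c(1)B_i$ for $i\ne k$, and every $k$-loop satisfies $c(r_k)=c(1)r_k$. By the choice of $V$, it follows that
\begin{equation}\label{type}
\tau(t)\in\tau(1)\,tU\qquad\text{for all }\tau\in T_k,\ t\in S_k .
\end{equation}

\medskip\noindent\textbf{2. Replace probabilities by integers.}
Let $W(\tau_1,\tau_2,\tau_3)$ be the probability that $c_1,c_2,c_3$ have types $\tau_1,\tau_2,\tau_3$. By Proposition \ref{triple} and the invariance of $\nu_k$, this function on $T_1\times T_2\times T_3$ has two properties:
\begin{enumerate}
\item[(a)] its marginal on $T_k\times T_l$ is invariant under the diagonal action of $s_i$, whenever $\{i,k,l\}=\{1,2,3\}$;
\item[(b)] its marginal on $T_k$ is invariant under $r_k$, for each $k$.
\end{enumerate}
Regard (a) and (b) as equations with one unknown for each triple in the support of $W$. They are homogeneous linear equations with integer coefficients, so their rational solutions are dense in their real solutions. They have a positive real solution, and hence a positive integer solution $W'$.

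Let $Y$ be a finite set consisting of $W'(\tau_1,\tau_2,\tau_3)$ copies of each triple in the support, and let $\pi_k\colon Y\to T_k$ be the projections. By part (1) of Proposition \ref{triple}, the point $f(y):=\pi_k(y)(1)\in X$ does not depend on $k$.

\medskip\noindent\textbf{3. Glue along the seams.}
Given a map between finite sets, an involution of the target that preserves the sizes of the fibers lifts to an involution of the source. Indeed, one uses a bijection and its inverse on each pair of exchanged fibers, and the identity on the other fibers. So (a) gives involutions $y\mapsto ys_i$ of $Y$, and (b) gives involutions $\iota_k$ of $Y$, such that
\begin{equation}\label{lifts}
\pi_k(ys_i)=\pi_k(y)\cdot s_i\quad(i\ne k),\qquad\quad \pi_k(\iota_k(y))=\pi_k(y)\cdot r_k .
\end{equation}

\medskip\noindent\textbf{4. Pass to a cover and glue along the cuffs.}
The involution $\iota_k$ need not commute with $s_a$ and $s_b$, and a finite cover repairs this. Let $Q$ be the group of permutations of $Y$ generated by $s_1,s_2,s_3$, acting on the right. Let $Q$ act on $\Omega=Y\times Q$ by $(y,q)h=(yh,qh)$. We extend $f$ and the $\pi_k$ to $\Omega$ through the first coordinate.

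Let $Q_k<Q$ be generated by $s_a$ and $s_b$, and choose representatives for the cosets $qQ_k$. Each point of $\Omega$ can be written uniquely as $(y,q)h$, with $y\in Y$, $q$ a representative, and $h\in Q_k$. Define
\[
\bigl((y,q)h\bigr)\,r_k=(\iota_k(y),q)\,h .
\]
This is an involution of $\Omega$ that commutes with $Q_k$. All the relations in \eqref{presentation} now hold, so $\Lambda$ acts on $\Omega$.

Let $\omega=(y,q)h$ as above, and write $h$ as a word in $s_a$ and $s_b$, which we may also read in $E_k$. By \eqref{lifts}, and because $r_k$ is central in $E_k$,
\[
\pi_k(\omega r_k)=\pi_k(y)\cdot r_kh=\pi_k(y)\cdot hr_k=\pi_k(\omega)\cdot r_k .
\]
Thus $\pi_k(\omega t)=\pi_k(\omega)\cdot t$ for all $t\in S_k$. Every $t\in S$ lies in some $S_k$, and then \eqref{type} gives
\[
f(\omega t)=(\pi_k(\omega)\cdot t)(1)=\pi_k(\omega)(t)\in f(\omega)\,tU .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

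\begin{proof}
Fix $\zeta\in(0,1)$, and let $U$ be given by Proposition \ref{injective}. By Theorem \ref{pattern} there is a $U$-pattern $(\Omega,f)$. Choose $\omega\in\Omega$. Since $\Omega$ is finite, $\Lambda_\omega\cap\Lambda_0$ has finite index in $\Lambda_0$, and so it is the fundamental group of a closed orientable surface of genus at least two. This group is torsion-free, so it meets the finite kernel of $\rho$ trivially. Hence it embeds in a conjugate of $\Gamma$, and therefore in $\Gamma$.
\end{proof}

\end{document}
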